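\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\let\le\leqslant
\let\ge\geqslant
\let\epsilon\varepsilon
\let\setminus\smallsetminus
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title{Finiteness and liftability of postcritically finite morphisms
of arbitrary degree in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
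\maketitle

\begin{abstract}
Consider separable morphisms of degree $d\ge2$ from $\BP^1$ to itself in
characteristic~$p$. We show that those lying in a non-trivial postcritically
finite family form a Zariski closed subset, whose codimension is exactly $p-2$
whenever $d\ge p$. Outside this subset there are only finitely many conjugacy
classes with a postcritical orbit of any given size. Each of them lifts to
characteristic zero with the same combinatorial type and the same profinite
geometric monodromy group.
\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Over $\BC$, Thurston rigidity \cite{DH} implies that the only non-trivial families
of postcritically finite morphisms $\BP^1\to\BP^1$ are the flexible Latt\`es
families. In odd characteristic, Pink \cite{Pink} and
Benedetto-Ingram-Jones-Levy \cite[Cor.~6.3]{BIJL} proved that no non-trivial
family exists in degree~$2$. Pink deduced that postcritically finite quadratic
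morphisms lift to characteristic zero, and asked what happens in higher degree.
Levy \cite{Levy1}, \cite{Levy2} studies higher degree under a strong tameness
hypothesis, which is automatic only if the degree $d$ is smaller than the
characteristic~$p$.

For $d\ge p$ finiteness fails badly; see Faber \cite{Faber} and Tedeschi
\cite{Ted}. Ingram \cite{Ing2} recently showed that postcritically finite families
of polynomials have dimension at most $\lfloor d/p\rfloor$, and that infinitely
many families attain this bound unless $p=d=2$. Since every morphism over
$\bar\BF_p$ is postcritically finite, it is conceivable that non-trivial families
are Zariski dense, or even that they pass through every $\bar\BF_p$-point.

\medskip
Our main result, Theorem \ref{Main}, determines the size of the failure. It says
that \emph{the union $E_d$ of all non-trivial postcritically finite families of
separable morphisms of degree $d$ is Zariski closed, and has codimension exactly
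$p-2$ for every $d\ge p$}. The complement of $E_d$ is the largest open set on
which Pink's finiteness statement holds (Corollary \ref{Finite}). It is dense if
and only if $p\neq2$, so Pink's condition on the characteristic is the right one
in every degree. On this open set we also obtain lifts to characteristic zero and
the invariance of the monodromy group (Section \ref{Lifts}), as well as an
analogue of Ingram's height comparison \cite{Ing1} (Corollary \ref{Height}).

The closedness is proved by intersection theory. To any family with marked points
we attach a volume, as in Yuan-Zhang \cite{YZ}. If it is positive, the curves on
which all marked points are preperiodic are not dense. We show that positivity
passes from a divisor defined by an orbit relation to the ambient variety (Lemma
\ref{Step}), using a determinant from Baker \cite{Baker1}. Thus a single rigid
point makes the volume positive. Over $\BC$, criteria of this kind are known by
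analytic methods; see Buff-Epstein \cite{BE} and DeMarco-Mavraki \cite{DM}.

The codimension takes more work. We must show that every subvariety of codimension
$\le p-3$ has positive volume, and we do so by induction on~$d$. At the boundary
of the subvariety the morphism degenerates to one of lower degree together with
finitely many `holes'. The bound on the codimension keeps the relevant
degenerations tame. We find a boundary divisor with a hole of infinite orbit
(Section \ref{Holes}), and impose orbit relations that send this hole into a
superattracting cycle. This forces a critical point to have an infinite orbit,
which supplies the one relation that the induction hypothesis does not provide
(Section \ref{Boundary}).

\medskip
Some questions remain. First, we do not describe all irreducible components
of~$E_d$. One source is a ramification index $\ge p$, and flexible Latt\`es maps
are another. Do all components of codimension $p-2$ come from the former? Second,
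for $d<p$ we prove only what the induction requires, and the resulting bound on
the codimension is not meant to be sharp. For $d=2<p$ the set $E_d$ is empty by
\cite{Pink} and \cite{BIJL}.

\bigskip\bigskip
\noindent{\bf\Large Part I: Moduli of postcritically finite morphisms}

\section{Flexible morphisms}
\label{Flexible}

Fix a prime $p$ and an integer $d\ge2$, and put $k:=\bar\BF_p$. Varieties are
integral and quasi-projective over~$k$. Subvarieties and curves in them are
closed and irreducible. A finite cover is a finite surjective morphism of
varieties. Points are scheme theoretic, and the dynamics at a point is taken over
an algebraic closure of its residue field. A property holds \emph{on} a variety
if it holds at the generic point. `Almost all' means all but finitely many.

The pairs $F=(F_0:F_1)$ of binary forms of degree $d$ form a projective space
$\BP^{2d+1}$. Morphisms of degree $d$ form the open subset $\Rat_d$ where the
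resultant $\Res$ is non-zero. Let $\Wr(F)$ be the Wronskian, the form of degree
$2d-2$ that homogenizes $F_0'F_1-F_0F_1'$. Separable morphisms form the open
subset $R_d\subset\Rat_d$ where $\Wr(F)\ne0$, and their critical points are the
zeros of $\Wr(F)$. The \emph{postcritical orbit} is the union of the forward
orbits of the critical values. The group $\PGL_2$ acts on $R_d$ by conjugation
with finite stabilizers, so all conjugacy classes are closed of dimension~$3$.

A \emph{family} is a variety $X$ with a morphism $f\colon X\to\Rat_d$ and finitely
many \emph{marked points} $a\colon X\to\BP^1$. We abbreviate $a_n:=f^n(a)$. If
$f$ lands in~$R_d$, the critical points can be marked on a finite cover of~$X$.

\begin{Lem}\label{Cut}
Given $r$ marked points and a closed point $x\in X$, there is a subvariety through
$x$ of codimension $\le r$ on which these marked points are preperiodic.
\end{Lem}

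\begin{Proof}
At $x$ everything is defined over a finite field, so each marked point satisfies
an equation $a_n=a_{n'}$ with $n\neq n'$. Take a component through $x$ of the
locus defined by these $r$ equations.
\end{Proof}

\begin{Def}
A morphism $f\in R_d(k)$ is \emph{flexible} if it lies on a curve in $R_d$ which
is not contained in a conjugacy class and whose generic point is postcritically
finite. A curve in $R_d$ is \emph{special} if all critical points and the three
points $0,1,\infty$ are preperiodic on it.
\end{Def}

\begin{Prop}\label{FlexSpecial}
A morphism $f\in R_d(k)$ is flexible if and only if it lies on a special curve.
\end{Prop}

\begin{Proof}
Only finitely many points have an $f$-orbit of size $\le n$. Hence only finitely
many conjugates of $f$ have orbits of size $\le n$ at $0,1,\infty$, and so a
special curve is not contained in a conjugacy class. Conversely, if $f$ is
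flexible, the conjugates of the given curve are dense in a subvariety of
dimension $4$ with postcritically finite generic point. Apply Lemma \ref{Cut} to
this subvariety and the points $0,1,\infty$.
\end{Proof}

\begin{Prop}\label{Wild}
Let $d\ge p$. The morphisms with a ramification index $\ge p$ form a non-empty
closed subset of $R_d$ of codimension $\le p-2$, and all its closed points are
flexible.
\end{Prop}

\begin{Proof}
The subset contains $x^d/(x-1)$. It is the image of a subset of $R_d\times\BP^1$
which is locally defined by $p-1$ equations and is finite over~$R_d$. So each of
its components has dimension $\ge 2d+3-p$. A point of ramification index $\ge p$
is a zero of the Wronskian of order $\ge p$, because index $p$ is wild. Thus
there are at most $2d-1-p$ distinct critical points on the component. Mark them
on a finite cover, add $0,1,\infty$, and apply Lemma \ref{Cut} with
$r\le 2d+2-p$.
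\end{Proof}

\begin{Thm}\label{Main}
\begin{enumerate}
\item[(a)] The flexible morphisms are the closed points of a Zariski closed subset
$E_d\subset R_d$.
\item[(b)] If $d\ge p$, then $E_d$ has codimension exactly $p-2$. If $d<p$, then
$E_d$ has codimension $\ge d-1$.
\end{enumerate}
\end{Thm}

The proof occupies Part II. We begin with the consequences.

\begin{Cor}\label{Finite}
Let $K\supset k$ be an algebraically closed field and $n$ an integer. Only
finitely many conjugacy classes in $(R_d\setminus E_d)(K)$ have a postcritical
orbit of size $\le n$, and each has a representative over~$k$. No larger open
subset of $R_d$ has this finiteness property for all~$n$.
\end{Cor}

\begin{Proof}
The locus in $R_d$ where the postcritical orbit has size $\le n$ is closed and
invariant under conjugation. A component of dimension $\ge4$ lies in~$E_d$, and
a component of dimension $3$ is a single conjugacy class. Conversely, an open set
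meeting $E_d$ contains almost all points of a special curve, and these lie in
infinitely many conjugacy classes.
\end{Proof}

\section{Lifts and monodromy groups}
\label{Lifts}

The two arguments in this section are those of Pink \cite[\S3--4]{Pink}, adapted
to degree~$d$. By Corollary \ref{Finite} it suffices to consider morphisms
over~$k$. The \emph{combinatorial type} of a postcritically finite morphism is
the set of its critical and postcritical points, together with the induced
self-map and the ramification indices.

\begin{Cor}\label{Lift}
Any $f\in(R_d\setminus E_d)(k)$ is the reduction of a morphism of degree $d$ over
a discrete valuation ring $\CO$ in a number field, whose generic fiber is
postcritically finite. The lift can be chosen so that reduction induces an
isomorphism of combinatorial types.
\end{Cor}

\begin{Proof}
Let $\Gamma\subset\BP^1(k)$ be the union of the orbits of $0,1,\infty$ and of the
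critical points. Let $e_\gamma$ be the ramification index at $\gamma\in\Gamma$.
By Proposition \ref{Wild} we have $e_\gamma<p$, and hence
$\sum e_\gamma=|\Gamma|+2d-2$.

Consider the scheme over $\BZ$ of separable morphisms $\tilde f$ of degree $d$
with disjoint sections $x_\gamma$ for $\gamma\in\Gamma$, where $x_\gamma=\gamma$
for $\gamma=0,1,\infty$. It is smooth of relative dimension $|\Gamma|+2d-2$. Let
$N$ be the closed subscheme where $\tilde f$ maps each $x_\gamma$ to
$x_{f(\gamma)}$ with multiplicity $\ge e_\gamma$. Locally it is defined by
$\sum e_\gamma$ equations, so it has dimension $\ge1$ at the point given by~$f$.

By the Hurwitz formula, at any point of $N$ the ramification indices are exactly
the $e_\gamma$, and there are no further critical points. Hence $\tilde f$
determines the $x_\gamma$ up to finitely many choices, and a curve in $N_k$
through our point would yield a special curve through~$f$. So our point is
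isolated in its fiber, and lies on a one-dimensional component of $N$ that
dominates $\Spec\BZ$. Take for $\CO$ a local ring of the normalization of this
component.
\end{Proof}

If $f$ has a finite postcritical orbit~$P$, the geometric \'etale fundamental group
of $\BP^1\setminus P$ acts on the rooted tree of iterated preimages of a base
point. Its image is the \emph{geometric monodromy group} of~$f$.

\begin{Cor}
In Corollary \ref{Lift}, there is an isomorphism of rooted trees which identifies
the geometric monodromy group of $f$ with that of the generic fiber of the lift.
\end{Cor}

\begin{Proof}
Let $U\subset\BP^1_\CO$ be the complement of the disjoint postcritical sections.
The iterates of the lift form a tower of finite \'etale coverings of~$U$. They
are tamely ramified along these sections, since $\CO$ has characteristic zero.
The fundamental group of the geometric generic fiber of $U$ therefore acts
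through the specialization homomorphism to the tame fundamental group of~$U_k$.
This homomorphism is surjective by \cite[exp.~XIII, \S2]{SGA1}.
\end{Proof}

\bigskip\bigskip
\noindent{\bf\Large Part II: The flexible locus}

\section{Volumes}
\label{Volumes}

Let $X$ be a family. Choose a projective compactification $\bar X$ to which
$f\colon X\to\BP^{2d+1}$ and the marked points extend. Let $\Phi$ be the pullback
of $\CO(1)$ under~$f$, and choose an ample class $H$ with $H-\Phi$ ample. For a
marked point $a$ let $[a_n]$ denote the nef class $a_n^*\CO(1)$. It lives on any
compactification of $X$ which dominates $\bar X$ and to which $a_n$ extends. We
always work on a sufficiently large such compactification; by the projection
formula the choice does not matter.

Write $D\preceq D'$ if $D'-D$ is the sum of a nef class and an effective
$\mathbb{Q}$-Cartier divisor supported outside~$X$. Such an inequality can be
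intersected with nef classes on the closure $\bar Y$ of any subvariety
$Y\subset X$.

The pair $(F_0(a_n),F_1(a_n))$ is the product of the coordinates of $a_{n+1}$ with
a section of $\Phi+d[a_n]-[a_{n+1}]$. This section divides the resultant, which
is a section of $2d\Phi$ without zeros in~$X$. Hence
$\pm([a_{n+1}]-d[a_n])\preceq 2dH$, and summation gives
\begin{equation}\label{Cauchy}
\pm\bigl(d^{-n'}[a_{n'}]-d^{-n}[a_n]\bigr)\ \preceq\ 4d^{-n}H
\qquad\text{for } n'\ge n.
\end{equation}
Replacing one factor at a time, we see that the intersection numbers on $\bar Y$
of the classes $d^{-n}[a_n]$ with each other and with fixed nef classes converge
as $n\to\infty$. We denote the limits by writing $L_a$ in place of
$d^{-n}[a_n]$. They are all $\ge0$, and those involving $L_a$ vanish if $a$ is
preperiodic on~$Y$. The number $\hat h(a):=L_a\cdot H^{\dim X-1}$ is the
canonical height of~$a$. Let $L$ be the sum of the $L_a$ over all marked points.

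\begin{Def}
A subvariety $Y\subset X$ is \emph{big} if its volume $L^{\dim Y}\cdot\bar Y$ is
positive.
\end{Def}

Closed points are big. Bigness is unaffected by passing to a dense open subset or
a finite cover. The next lemma is the argument of Dimitrov-Gao-Habegger
\cite{DGH} and Yuan-Zhang \cite{YZ}.

\begin{Lem}\label{Siu}
If $Y$ is big, there exist $\epsilon>0$ and a dense open $U\subset Y$ such that
$L\cdot\bar C\ge\epsilon H\cdot\bar C$ for every curve $C\subset Y$ meeting~$U$.
\end{Lem}

\begin{Proof}
We may assume that $m:=\dim Y>0$. Put $A_n:=\sum_a d^{-n}[a_n]$. For a small
rational $\epsilon>0$ and all large $n$ we have
$A_n^m>mA_n^{m-1}\cdot2\epsilon H$ on~$\bar Y$. By Siu's inequality
\cite[Thm.~2.2.15]{Laz}, a difference $A-B$ of nef classes with
$A^m>mA^{m-1}B$ is big. So a multiple of $A_n-2\epsilon H$ has a non-zero section
on~$\bar Y$. Let $U$ be the locus in $Y$ where it does not vanish. Then
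$A_n\cdot\bar C\ge2\epsilon H\cdot\bar C$. If $n$ was chosen large enough,
(\ref{Cauchy}) gives $(A_n-L)\cdot\bar C\le\epsilon H\cdot\bar C$ for all~$C$.
\end{Proof}

\begin{Lem}\label{Step}
Let $a$ be a marked point which is preperiodic on a prime divisor $Y\subset X$,
but not on~$X$. Then $\hat h(a)>0$. If $Y$ is big, so is~$X$.
\end{Lem}

\begin{Proof}
For a morphism $f$ of degree $d$ over a field, the sheaf $f_*\CO(d-1)$ is trivial,
because its twist by $\CO(-1)$ has no cohomology. So for all $j\ge0$
multiplication gives an isomorphism
$$H^0(\CO(d-1))\otimes f^*H^0(\CO(j))\ \cong\ H^0(\CO(d-1+dj)).$$
Put $N:=d^n$. By induction, the $N$ products $\prod_{t=0}^{n-1}\mu_t\circ F^t$,
with monomials $\mu_t$ of degree $d-1$, are a basis of the binary forms of degree
$N-1$.

Now consider the $N\times N$ matrix with entries $\prod_{t}\mu_t(a_{j+t})$, whose
rows are indexed by the tuples $(\mu_t)$ and whose columns by $0\le j<N$. Its
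determinant is a section of $(d-1)\sum_{j,t}[a_{j+t}]$. By the above, locally on
$X$ it is a unit times the homogeneous Vandermonde determinant
$\prod_{i<j<N}a_i\wedge a_j$. It is non-zero because $a$ is not preperiodic. If
the orbit of $a$ on $Y$ has $s$ elements, at least $N^2/2s-N/2$ of the factors
vanish on~$Y$. Let $m:=\dim X$, and let $M$ be either $H$ or~$L$. Intersecting
with $M^{m-1}$ and using (\ref{Cauchy}) we find
$$\Bigl(\frac{N^2}{2s}-\frac N2\Bigr)\,M^{m-1}\cdot\bar Y\ \le\
(d-1)\sum_{j<N,\ t<n}\bigl(d^{j+t}L_a+4H\bigr)\cdot M^{m-1}.$$
If $L_a\cdot M^{m-1}=0$, the right hand side is $O(nN)$, and letting $n\to\infty$
shows that $M^{m-1}\cdot\bar Y=0$. The case $M=H$ gives the first assertion. The
case $M=L$ gives the second, because $L^m\ge L_a\cdot L^{m-1}$.
\end{Proof}

Together with Lemma \ref{Cut} this shows that every marked point which is not
preperiodic on $X$ has $\hat h(a)>0$.

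\section{Special curves}
\label{Special}

In any family $X$, call a curve \emph{special} if all marked points are preperiodic
on it. Call a closed point \emph{rigid} if it lies on no special curve. By Lemma
\ref{Siu}, the special curves in a big subvariety are not dense in it.

\begin{Prop}\label{Closed}
Every subvariety containing a rigid point is big. The non-rigid points are the
closed points of a Zariski closed subset of~$X$.
\end{Prop}

\begin{Proof}
Let $Y$ be a subvariety of positive dimension through a rigid point~$x$. Some
marked point is not preperiodic on~$Y$. By Lemma \ref{Cut} it is preperiodic on a
prime divisor of $Y$ through~$x$. This divisor is big by induction on the
dimension, so $Y$ is big by Lemma \ref{Step}.

Now let $Z$ be an irreducible component of the closure of the union of all special
curves. The special curves in $Z$ are dense in~$Z$. Thus $Z$ is not big, and
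hence contains no rigid point.
\end{Proof}

Apply this to a finite cover $X\to R_d$ on which the marked points are the critical
points and $0,1,\infty$. The special curves in $R_d$ are the images of those
in~$X$. In view of Proposition \ref{FlexSpecial}, \emph{this proves Theorem
\ref{Main}~(a)}. The same argument has a quantitative form.

\begin{Cor}\label{Height}
There is an $\epsilon>0$, depending only on $p$ and~$d$, with the following
property. Let $K$ be the function field of a curve over~$k$. Every
$f\in(R_d\setminus E_d)(\bar K)$ has a conjugate whose Weil height in
$\BP^{2d+1}$ is at most $\epsilon^{-1}\sum_c\hat h_f(c)$, where $c$ runs through
the critical points with multiplicity.
\end{Cor}

\begin{Proof}
By Proposition \ref{Closed}, Lemma \ref{Siu} and noetherian induction, there is an
$\epsilon>0$ with $L\cdot\bar C\ge\epsilon\Phi\cdot\bar C$ for all curves
$C\subset X$ containing a rigid point. Apply this to a conjugate of $f$ for which
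$0,1,\infty$ are preperiodic.
\end{Proof}

For later use we record one more consequence, for an arbitrary family~$X$.

\begin{Lem}\label{Indep}
Let $V\subset X$ be a subvariety containing a rigid point. Let $a$ and $c$ be
marked points such that $a$ is preperiodic on $V$ but not on~$X$, and $c$ is not
preperiodic on~$V$. Then $a$ and $c$ are simultaneously preperiodic on only
finitely many prime divisors of~$X$.
\end{Lem}

\begin{Proof}
The proof of Proposition \ref{Closed} descends from $X$ to the rigid point in
$m:=\dim X$ steps, each using one marked point. We may use $a$ and a divisor
containing $V$ in the first step, and $c$ in the second. Forget all but the $m$
marked points used. Then $X$ is still big by Lemma \ref{Step}. By Lemma \ref{Cut}
with $r=m-2$, a prime divisor on which $a$ and $c$ are preperiodic is now covered
by special curves. It therefore misses the open set $U$ of Lemma \ref{Siu}.
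\end{Proof}

\section{Periodic critical points}
\label{Periodic}

In the following lemma, $k$ may be replaced by any algebraically closed field.

\begin{Lem}\label{Many}
Let $X\to R_d$ be a family with a marked point $a$ such that $\hat h(a)>0$.
\begin{enumerate}
\item[(a)] If $a$ is critical, it is periodic on infinitely many prime divisors
of~$X$, and the periods are unbounded.
\item[(b)] Let $z$ be a marked critical point of exact period $q\ge3$ on~$X$. Then
the orbit of $a$ meets $z$ on infinitely many prime divisors of~$X$.
\end{enumerate}
\end{Lem}

\begin{Proof}
We may assume that $\bar X$ is normal. Each prime divisor $w$ of $\bar X$ defines
an absolute value on the function field, and hence a chordal metric $\delta_w$
on~$\BP^1$. In (a) put $z:=a$ and $q:=1$. By the product formula, for $n\ge1$ we
have
$$-\sum_w\deg_H(w)\log\delta_w(a_{qn},z)\ \ge\ d^{qn}\hat h(a)-O(1).$$
It suffices to show that each individual summand is $o(d^{qn})$. The periods in
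(a) are then unbounded, since each period occurs on only finitely many divisors.
So fix $w$ and pass to the completion.

In (a) we use an argument of Przytycki \cite{Prz}. The map $f$ has a Lipschitz
constant $\Lambda\ge1$. As $a$ is critical, there is a $C$ such that $f$ has
Lipschitz constant $C\rho$ on the closed disc of any radius $\rho$ around~$a$.
Suppose that $\rho:=\delta_w(a_n,a)<(C\Lambda^n)^{-1}$ for some $n\ge1$. Then
$f^n$ maps this disc to itself and is a strict contraction there. So the orbit of
$a$ converges to a cycle. As $a$ is not periodic, the $\delta_w(a_j,a)$ for
$j\ge1$ are then bounded away from zero. In either case
$-\log\delta_w(a_n,a)=O(n)$.

In (b) the local degree $e$ of $f^q$ at $z$ satisfies $2\le e<d^q$, because $f$ has
at most two totally ramified points. On a small disc around $z$ we have
$\delta_w(f^q(x),z)=C\delta_w(x,z)^e\le\delta_w(x,z)$. Whether or not the
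sequence $a_{qn}$ enters this disc, we get $-\log\delta_w(a_{qn},z)=O(e^n)$.
\end{Proof}

The next result starts the induction on~$d$. Its outline follows McMullen
\cite{McM}, and it uses two known theorems. The first says that for $d<p$ all
multipliers of a postcritically finite morphism over a function field of
characteristic $p$ are algebraic over~$\BF_p$ \cite[Cor.~1.7]{BIJL}. The second
says that for a non-isotrivial morphism over a function field, every point of
canonical height zero is preperiodic \cite{Baker2}.

\begin{Prop}\label{SmallDegree}
If $d<p$, every point of $E_d$, closed or not, is postcritically finite.
\end{Prop}

\begin{Proof}
It suffices to treat the generic point $f$ of a component $Z$ of~$E_d$. Let
$\chi_n(T)$ be the monic polynomial whose roots are the multipliers of the fixed
points of~$f^n$, with multiplicity. Its coefficients are conjugation invariant
regular functions on $\Rat_d$ (see \cite{Sil}). By the first theorem they are
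constant on special curves. A dense subset of $Z$ is thus covered by subvarieties
of dimension $4$ on which all $\chi_n$ are constant. Hence the multipliers of $f$
generate a field of transcendence degree $\le\dim Z-4$ over~$k$.

Conjugate $f$ to a morphism over an algebraically closed field $\Omega$ of minimal
transcendence degree over~$k$. This degree is $\ge\dim Z-3$. So there is an
algebraically closed subfield $k'\subset\Omega$ containing all multipliers, over
which $\Omega$ has transcendence degree~$1$. We obtain a non-isotrivial family
over a curve over~$k'$ on which all $\chi_n$ are constant.

Suppose that a critical point is not preperiodic. By the second theorem and Lemma
\ref{Many}~(a), some members of the family have superattracting cycles of
arbitrarily large period~$n$. For these $n$ we have $T^n\mid\chi_n$. Fixed points
of multiplier $0$ are simple, so every member has at least $n$ superattracting
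periodic points. This is absurd for large~$n$.
\end{Proof}

\section{Mild degenerations}
\label{Mild}

Any point $F\in\BP^{2d+1}$ factors as $F=hg$, where $h=\gcd(F_0,F_1)$ and $g$ is a
morphism of degree $d-\deg h$. As in DeMarco \cite{DeM}, the zeros of $h$ are
called \emph{holes}. The points with $\deg h=\ell$ form an irreducible locally
closed subset $\Sigma_{d,\ell}$ of dimension $2d+1-\ell$.

Orbits at $F$ are always taken under~$g$, and include their starting point. A
point of $\BP^1$ is \emph{free} if its orbit is infinite and contains no hole. If
an infinite orbit contains holes and $a$ is the last of them, then $g(a)$ is
free. A cycle is \emph{clean} if it contains a critical point of $g$ but no hole.

\begin{Lem}\label{Generize}
Consider morphisms $F\colon X\to\BP^{2d+1}$ and $v\colon X\to\BP^1$. Suppose that
the orbit of $v$ at a point $b\in X$ contains no hole. Then on every subvariety
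containing~$b$, the orbit of $v$ contains no hole and has at least as many
elements as at~$b$.
\end{Lem}

\begin{Proof}
The homogeneous iterate $F^n(v)$ is non-zero at a point if and only if none of
$v,\dots,g^{n-1}(v)$ is a hole there, and it then represents $g^n(v)$.
\end{Proof}

\begin{Def}
A point $F=hg$ is \emph{mild} if $g$ is non-constant and $e_x(g)+\ord_xh<p$ for all
$x\in\BP^1$, where $e_x$ denotes the ramification index.
\end{Def}

At a mild point $g$ is separable and tamely ramified, and $\Wr(F)=h^2\Wr(g)\neq0$.

\begin{Lem}\label{MildCodim}
The mild points form an open subset of $\BP^{2d+1}$. For $\ell<d$ the non-mild
points have codimension $\ge p-2$ in $\Sigma_{d,\ell}$.
\end{Lem}

\begin{Proof}
A point fails to be mild if and only if some non-trivial linear combination of
$F_0$ and $F_1$ is zero or has a zero of order $\ge p$. This is a closed
condition. For fixed $x$ and $e\ge1$, the conditions $e_x(g)\ge e$ and
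$\ord_xh\ge p-e$ define a subset of codimension at least $(e-1)+(p-e)$. Letting
$x$ vary lowers this by at most~$1$.
\end{Proof}

Let $K\supset k$ be a complete algebraically closed non-archimedean field. Let $f$
be a morphism of degree $d$ over $K$ whose reduction $hg$ is mild. Write
$D_x\subset\BP^1(K)$ for the residue class of a point~$x$. Reducing the equation
$f=w$ shows that the number of its solutions in~$D_x$, with multiplicity, is
\begin{equation}\label{Count}
\ord_xh+e_x(g)\quad\text{if } w\in D_{g(x)},
\qquad\text{and}\qquad \ord_xh\quad\text{otherwise.}
\end{equation}
Let $D$ be an open disc contained in a residue class. Each component $U$ of
$f^{-1}(D)$ is an open disc with some number $s\ge0$ of closed discs removed, and
maps onto $D$ with some degree~$n$ (see \cite[\S3]{BIJL}). As $f$ fixes the Gauss
point, $U$ lies in a residue class. So $n<p$ by (\ref{Count}). Part (a) below is
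the usual tame Hurwitz formula, and part (c) is a variant of
\cite[Thm.~1.5]{BIJL}.

\begin{Lem}\label{Local}
In this situation, counting critical points with multiplicity, we have:
\begin{enumerate}
\item[(a)] The component $U$ contains exactly $n+s-1$ critical points. If $w\in D$
and $D\setminus\{w\}$ contains no critical value, then $U$ is a disc containing
exactly one preimage of~$w$.
\item[(b)] If $a$ is a hole, $D_{g(a)}$ contains two distinct critical values. At
most $2\ord_ah-2$ critical points in $D_a$ are mapped outside $D_{g(a)}$.
\item[(c)] If the orbit of a hole meets a clean cycle, $f$ is not postcritically
finite.
\end{enumerate}
\end{Lem}

\begin{Proof}
(a) Choose coordinates with $\infty\notin U$ and $D$ centered at~$0$. Near the
outer boundary of $U$ the Laurent expansion of $f$ has a dominant exponent
$n_0>0$. Near the inner boundaries it has dominant exponents
$-n_1,\dots,-n_s<0$. Counting zeros gives $\sum n_i=n$, so no $n_i$ is divisible
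by~$p$. Thus $f'$ has dominant exponents $n_0-1$ and $-n_i-1$, and hence has
$n+s-1$ zeros in~$U$. Under the additional assumption this number also equals
$n-|U\cap f^{-1}(w)|$, which implies the rest.

(b) Put $e:=e_a(g)$. Let $U$ be the component of $f^{-1}(D_{g(a)})$ whose outer
boundary is that of~$D_a$, so that $n_0=e$. By (\ref{Count}) we have
$f(D_a)=\BP^1(K)$, and so $s\ge1$. By (a) this gives the first assertion. It also
shows that $U$ contains $n+s-1\ge e+1$ critical points. The reduction of the
Wronskian shows that $D_a$ contains $2\ord_ah+e-1$ critical points in all.

(c) Suppose that the postcritical orbit $P$ is finite. Call an open disc in a
residue class \emph{small} if it contains at most one point of~$P$. Since
$f(P)\subset P$, part (a) shows that every component of the preimage of a small
disc is a small disc.

Let $z$ lie on the clean cycle and have period~$q$. Then $f^q$ maps $D_z$ onto
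itself with degree $\ge2$. It therefore has a fixed point in~$D_z$, to which its
iterates converge uniformly on closed subdiscs. This fixed point lies in some
small disc. So every closed subdisc of $D_z$ is mapped into a small disc by an
iterate of~$f$, and hence lies in a small disc. It follows that $D_z$ is small.
If $x$ is not a hole, $D_x$ is a component of $f^{-1}(D_{g(x)})$. Going backwards
along the given orbit to its last hole~$a$, we find that $D_{g(a)}$ is small.
This contradicts~(b).
\end{Proof}

\section{Boundary divisors}
\label{Boundary}

\begin{Def}
A \emph{model} is a projective variety $X$ with a finite morphism
$$\bigl(F,(c_i),(v_i)\bigr)\colon\ X\longrightarrow
\BP^{2d+1}\times(\BP^1)^{2d-2}\times(\BP^1)^{2d-2},$$
such that on $X$ we have $F\in R_d$, the $c_i$ are the critical points with
multiplicity, and $v_i=F(c_i)$. Its \emph{boundary} is the divisor $\Res=0$. The
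model is \emph{big} if its open part over~$R_d$, with the marked points $c_i$ and
$0,1,\infty$, is big.
\end{Def}

\begin{Lem}\label{Values}
Let $b$ be a mild point in the boundary of a model $X$, with $F(b)=hg$.
\begin{enumerate}
\item[(a)] The critical values of $g$ and the images of the holes are among the
$v_i(b)$.
\item[(b)] The residue field $k(b)$ is algebraic over the field generated by $g$
and the $v_i(b)$. Its transcendence degree over $k(g)$ is at most $2\deg h-1$.
\item[(c)] If the orbit of some hole is infinite or meets a clean cycle, then $F$
is not postcritically finite on~$X$.
\end{enumerate}
\end{Lem}

\begin{Proof}
Apply Lemma \ref{Local} to a discrete valuation of the function field centered
at~$b$. Then (a) follows from Lemma \ref{Local}~(b). The holes are preimages of
some $v_i(b)$, and the $c_i(b)$ are the zeros of $h^2\Wr(g)$. This gives the
first assertion of~(b). If $c_i(b)$ is not a hole, $v_i(b)$ is a critical value
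of~$g$. For a hole~$a$, the $v_i(b)$ with $c_i(b)=a$ consist of $g(a)$ and at most
$2\ord_ah-2$ further points. Summing over the holes gives the second assertion.

If a hole has an infinite orbit, some $v_i(b)$ is free by (a), and we apply Lemma
\ref{Generize}. The other case of (c) is Lemma \ref{Local}~(c).
\end{Proof}

Call a prime divisor $Y$ of a model \emph{admissible} if on $Y$ the point $F=hg$ is
mild, $2\le\deg g<d$, and $g\notin E_{\deg g}$.

\begin{Lem}\label{Extend}
Let $Y\subset X$ be admissible, and let $v\in\{c_i,v_i,0,1,\infty\}$ be free
on~$Y$. For almost all prime divisors $Y_1\subset Y$ on which $v$ is preperiodic,
there is a model $X_1\subset X$ in which $Y_1$ is an admissible divisor, and such
that $X$ is big if $X_1$ is big.
\end{Lem}

\begin{Proof}
On a dense open subset of $Y$ the degree of $g$ is constant, the conditions for
admissibility hold, and $Y$ meets no other component of the boundary. Let $Y_1$
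meet this subset, and suppose that $g^n(v)=g^{n'}(v)$ on $Y_1$ with $n\ne n'$.
The section $F^n(v)\wedge F^{n'}(v)$ vanishes on $Y_1$ but not on~$Y$. Let $X_1$
be a component containing $Y_1$ of its zero locus in~$X$. It is not a component
of the boundary, and its generic point is mild. So it is a model. On $X_1$ the
point $v$ is preperiodic, but on $X$ it is not, by Lemma \ref{Generize}. Now apply
Lemma \ref{Step}, with the marked point $c_i$ if $v=v_i$.
\end{Proof}

\begin{Prop}\label{Criterion}
Let $X$ be a model with an admissible divisor~$Y$. Then $X$ is big if one of the
following holds on~$Y$:
\begin{enumerate}
\item[(a)] The orbit of some hole meets a clean cycle.
\item[(b)] There are a clean cycle of period $\ge3$ and a hole with infinite orbit.
\end{enumerate}
\end{Prop}

\begin{Proof}
(a) We use induction on $\dim Y$. If $Y$ is a point, $X$ is a curve. By Lemma
\ref{Values}~(c) some critical point is not preperiodic on it. This point has
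positive canonical height, so $X$ is big.

Let $\dim Y>0$. Suppose that all $v_i$ and $0,1,\infty$ are preperiodic on~$Y$.
Then $g$ is postcritically finite by Lemma \ref{Values}~(a), and every curve in
the closure of $g$ is special. As $g\notin E_{\deg g}$, it follows that $g$ is
defined over~$k$. So are the preperiodic points~$v_i$, and Lemma \ref{Values}~(b)
gives $\dim Y=0$, a contradiction.

Thus one of these points has an infinite orbit. By Lemma \ref{Values}~(a) one of
them, say~$v$, is even free. By Lemma \ref{Cut}, the prime divisors $Y_1\subset Y$
on which $v$ is preperiodic cover the closed points of a dense open subset. So
there are infinitely many. Condition (a) persists on almost all of them, and we
conclude by Lemma \ref{Extend} and induction.

(b) The clean cycle contains some~$c_j$, and the image of some hole is a free
point~$v_i$. By Lemma \ref{Many}~(b) the orbit of $v_i$ meets $c_j$ on infinitely
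many prime divisors $Y_1\subset Y$. On almost all of them the cycle of $c_j$ is
still clean, and $v_i$ is still the image of a hole. Apply Lemma \ref{Extend}
and~(a).
\end{Proof}

\section{Holes with infinite orbit}
\label{Holes}

We first find a hole with infinite orbit somewhere in the boundary, possibly in
high codimension. Then we extend it to a divisor.

\begin{Lem}\label{Wander}
Let $Z\subset R_d$ be a subvariety of codimension $\gamma\le\min(p-3,d-2)$. Its
closure $\bar Z\subset\BP^{2d+1}$ contains a mild point $h_0h_1g$ with the
following properties, where $m:=\deg h_0\ge0$ and $\ell:=\deg h_1\ge1$.
\begin{enumerate}
\item[(a)] The closure of $h_1g$ in $\Sigma_{d-m,\ell}$ has codimension
$\le\gamma+1-m-\ell$, and $h_0$ is algebraic over $k(h_1g)$.
\item[(b)] The orbit of each zero of $h_0$ is finite or meets a zero of~$h_1$.
\item[(c)] Some zero of $h_1$ has an infinite orbit.
\end{enumerate}
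\end{Lem}

\begin{Proof}
Let $m\le\gamma$ be maximal such that $\bar Z\cap\Sigma_{d,m}$ contains a
subvariety $S_0$ of codimension $\le\gamma$ in $\Sigma_{d,m}$ on which all holes
are preperiodic. The value $m=0$ qualifies. Write the generic point of $S_0$ as
$h_0g_0$, and let $\bar S_0$ be the closure of $(h_0,g_0)$ in
$\BP^m\times\BP^{2(d-m)+1}$. Multiplication is a finite morphism
$\bar S_0\to\bar Z$. As $\deg g_0\ge2$, the preperiodic holes are algebraic over
$k(g_0)$. So the image $Z_0\subset\BP^{2(d-m)+1}$ of $\bar S_0$ has the same
dimension as~$S_0$, which is $\ge2d+1-m-\gamma>0$.

Let $B$ be a component of $Z_0\cap\{\Res=0\}$, with generic point
$h_1g\in\Sigma_{d-m,\ell}$. Then $\dim B\ge 2d-m-\gamma$, which is the bound
in~(a). In particular $m+\ell\le\gamma+1<d$. Choose a subvariety of $\bar S_0$
that maps onto~$B$, and denote its generic point by $(h_0,h_1g)$. It has dimension
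$\dim B$, which completes~(a). Its image has codimension $\le\gamma+1-\ell\le\gamma$
in $\Sigma_{d,m+\ell}$. So $h_0h_1g$ is mild by Lemma \ref{MildCodim}.

Assertion (b) follows from Lemma \ref{Generize} in degree $d-m$, applied to a
finite cover of $\bar S_0$ on which the zeros of $h_0$ are marked. If
$m+\ell\le\gamma$, then (c) follows from (b) and the maximality of~$m$. If
$m+\ell=\gamma+1$, then $h_1g$ is the generic point of $\Sigma_{d-m,\ell}$
by~(a). The zeros of $h_1$ are then transcendental over the generic morphism $g$
of degree $\ge1$, and (c) holds again.
\end{Proof}

\begin{Lem}\label{Divisor}
Let $a$ be a hole at a mild point $b$ of a model~$X$, with $F(b)=hg$. After
replacing $X$ by a finite cover and $b$ by a point above it, there are a prime
divisor $Y\ni b$ and an index $i$ such that $v_i$ is the image of a hole on~$Y$,
and $v_i(b)=g(a)$.
\end{Lem}

\begin{Proof}
No iteration is involved, so we may choose coordinates over $k$ on the source and
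the target independently. Arrange that no $v_i(b)$ is~$\infty$, that $\infty$ is
not a hole, and that $g(\infty)\ne\infty$. Then the denominator of $F$ can be
taken monic of degree $d$ over the local ring $\CO$ at~$b$. After passing to a
normal finite cover it has distinct roots $x_1,\dots,x_d\in\CO$. On $X$ the
morphism is
$$f(x)\ =\ r_0+\sum_{l=1}^d\frac{r_l}{x-x_l},$$
with $r_0\in\CO$ and non-zero rational functions $r_1,\dots,r_d$.

We claim that $u_{jl}:=r_l/(x_j-x_l)$ lies in $\CO$ for all $j\neq l$. Consider the
valuation attached to a prime of height one of~$\CO$. The reduction is mild, and
$D_\infty$ contains no critical value. By Lemma \ref{Local}~(a), the preimage of
$D_\infty$ is a disjoint union of discs $U_l\ni x_l$, each of which $1/f$ maps
isomorphically onto the open unit disc. The derivative of $1/f$ at $x_l$ is
$1/r_l$, so $U_l$ has radius $|r_l|$. Hence $|r_l|\le|x_j-x_l|$. The claim follows
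because $\CO$ is normal.

In particular $r_l\in\CO$. At any point of $\Spec\CO$ where $r_l\neq0$, the root
$x_l$ is simple. Thus at every point of $\Spec\CO$ the holes are the $x_l$ with
$r_l=0$, and the reduced morphism is obtained by omitting these terms from the
sum.

Among the indices $j$ with $x_j(b)=a$, choose one for which the ideal $(r_j)$ is
maximal with respect to inclusion. Then $r_j(b)=0$. Let $Y$ be a component
through $b$ of the divisor of~$r_j$. On $Y$ the point $x_j$ is a hole, and its
image is the restriction of
$$w\ :=\ r_0+\sum_{l\in I}u_{jl}\ \in\ \CO,\qquad
I:=\{\,l\ge1\mid r_l\neq0\text{ on }Y\,\}.$$
By Lemma \ref{Values}~(a) we have $w=v_i$ on $Y$ for some~$i$. It remains to show
that $w(b)=g(a)$. The term $r_0$ and the terms with $r_l(b)\neq0$ add up to
$g(a)$. So let $l\in I$ with $r_l(b)=0$, and suppose that $u_{jl}(b)\ne0$. Then
$(r_l)=(x_j-x_l)\supset(r_j)$ and $x_l(b)=a$. By maximality $(r_l)=(r_j)$, which
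contradicts $l\in I$.
\end{Proof}

\section{Proof of Theorem \ref{Main}}
\label{ProofMain}

Part (a) was proved in Section \ref{Special}. By Proposition \ref{Wild}, part (b)
follows once we show that $E_d$ has codimension $\ge\min(p-2,d-1)$ for all
$d\ge2$. We use induction on~$d$. Suppose that $E_d$ has a component $Z$ of
codimension $\gamma\le\min(p-3,d-2)$. Choose a model $X$ whose image in
$\BP^{2d+1}$ is~$\bar Z$. Special curves are dense in~$Z$, so neither $X$ nor any
finite cover of it is big.

Take a point $h_0h_1g$ as in Lemma \ref{Wander}, and let $b$ be a closed point of
the fiber of $X$ over it. By Lemma \ref{Values}~(c) the generic point of $Z$ is
not postcritically finite. So $d\ge p$ by Proposition \ref{SmallDegree}, and hence
$\gamma\le d-3$. Put $d':=\deg g=d-m-\ell$ and $\gamma':=\gamma+1-m-\ell$. Then
$$0\ \le\ \gamma'\ \le\ \min(p-3,d'-2).$$
In particular $2\le d'<d$. The closure of $g$ has codimension $\le\gamma'$
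in~$R_{d'}$, so $g\notin E_{d'}$ by the induction hypothesis.

Let $S$ be a finite cover of a dense open subset of the closure of~$b$. We choose
it so that $g$ defines a family $S\to R_{d'}\setminus E_{d'}$, the holes are
morphisms $S\to\BP^1$, and $h_1g\colon S\to\Sigma_{d-m,\ell}$ has finite fibers.
Mark the holes, the critical points of~$g$, and $0,1,\infty$. On a special curve
in $S$ the morphism $g$ would be constant, and then so would the holes. Hence
every closed point of $S$ is rigid.

\begin{Lem}\label{Last}
There are a critical point $c$ of~$g$, a hole~$a$, and infinitely many prime
divisors $S_1\subset S$, such that $c$ is free on~$S$, while on each $S_1$ the
point $c$ lies on a clean cycle and $g(a)$ is free.
\end{Lem}

\begin{Proof}
We have $\dim S\ge2d'+1+\ell-\gamma'\ge\ell+5$. By Lemma \ref{Cut} there is a
subvariety $V\subset S$ of dimension $\ge5$ on which the zeros of $h_1$ are
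preperiodic. By Lemma \ref{Wander}~(b) all holes are preperiodic on~$V$. Some
critical point $c$ is not preperiodic on~$V$, for otherwise Lemma \ref{Cut}
applied to $0,1,\infty$ would give a special curve. It follows that $c$ is free
on~$S$.

By Lemma \ref{Many}~(a) the point $c$ is periodic on infinitely many prime
divisors~$S_1$. By Lemma \ref{Indep}, a hole with infinite orbit on $S$ still has
an infinite orbit on almost all of them. The orbit of any other hole is finite
on~$S$, and so it avoids $c$ on almost all~$S_1$. Thus on almost all $S_1$ the
cycle of $c$ is clean. By Lemma \ref{Wander}~(c) some hole also has an infinite
orbit there, so the image of some hole is free. As there are only finitely many
holes, the same one serves for infinitely many~$S_1$.
\end{Proof}

Apply Lemma \ref{Divisor} to $b$ and~$a$, replacing $X$ and $S$ by finite covers. We
obtain a prime divisor $Y\subset X$ containing the image of~$S$, and a point $v_i$
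which is the image of a hole on $Y$ and equals $g(a)$ on~$S$. Also $c=c_j$ on $S$
for some~$j$. Write $F=h_Yg_Y$ on~$Y$, and put $d_Y:=\deg g_Y$. By Lemma
\ref{Generize} the point $c_j$ is free on~$Y$. Being a zero of $h_Y^2\Wr(g_Y)$, it
is a critical point of~$g_Y$.

\begin{Lem}
The divisor $Y$ is admissible.
\end{Lem}

\begin{Proof}
Its generic point is mild because $b$ is, and we have $2\le d'\le d_Y<d$. If
$d_Y<p$, then $g_Y\notin E_{d_Y}$ by Proposition \ref{SmallDegree}, since $g_Y$
is not postcritically finite. Suppose that $d_Y\ge p$. We have
$\dim Y=2d-\gamma$. By Lemma \ref{Values}~(b), the closure of $g_Y$ has dimension
at least
$$(2d-\gamma)-\bigl(2(d-d_Y)-1\bigr)\ =\ 2d_Y+1-\gamma.$$
Its codimension is thus $\le p-3$, and $g_Y\notin E_{d_Y}$ by the induction
hypothesis.
\end{Proof}

Now let $S_1$ be as in Lemma \ref{Last}, and let $q$ be the period of $c$ on it.
The section $F^q(c_j)\wedge c_j$ vanishes on the image of $S_1$ but not on~$Y$.
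Let $Y_1$ be a component of its zero locus in $Y$ which contains that image. By
Lemma \ref{Generize}, on $Y_1$ the point $c_j$ lies on a clean cycle of exact
period~$q$, and $v_i$ is free. Each period occurs for only finitely many~$S_1$, so
we obtain prime divisors $Y_1\subset Y$ with arbitrarily large~$q$.

For large $q$ the point $v_i$ is still the image of a hole on~$Y_1$, and Lemma
\ref{Extend} applies with $v=c_j$. The resulting model $X_1$ is big by Proposition
\ref{Criterion}~(b). Hence $X$ is big. This contradiction completes the proof of
Theorem \ref{Main}.

\end{document}
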